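\documentclass[leqno,10pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Jc}{\mathcal J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Nd}{N_{\tt d}}
\newcommand{\Ns}{N_{\tt s}}
\DeclareMathOperator{\tail}{Tail}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Mean value inequalities for nonlocal kinetic equations]{Two-sided mean value inequalities for kinetic equations with nonlocal diffusions}
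\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study kinetic equations driven by a symmetric, merely measurable jump kernel of order $2s\in(0,2)$. We prove that the value of a nonnegative solution at a point is comparable, from above and from below, to one explicit weighted mean over a backward cone. This gives a necessary and sufficient condition on the nonlocal tail for local boundedness. It also identifies the Lorentz space $L^{N_{\tt d}/(2s),1}$ as the largest rearrangement-invariant space in which the tail can be measured, and so sharpens the estimate of Anceschi, Palatucci and Piccinini. We then show that the strong Harnack inequality holds without any tail for global solutions, whereas for solutions that are global only in velocity it holds if and only if the dimension is one. The proofs use a sharp lower bound for the fundamental solution, which matches the recent upper bound of Auscher and Niebel.
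\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A solution of a nonlocal kinetic equation may be large at a point because of its values at distant velocities. In this paper we determine the size of this effect up to a multiplicative constant, and we derive from it optimal forms of the local boundedness estimate and of the strong Harnack inequality.

Let $n\ge1$, $s\in(0,1)$, and let $U\subset\R^{1+n}$ and $O\subset\R^n$ be open. We consider
\begin{equation}\label{eq}
(\partial_t+v\cdot\nabla_x)f=\Lc f+h\quad\text{in }\Omega=U\times O,
\qquad
\Lc f(v)=\mathrm{p.v.}\int_{\R^n}\big(f(w)-f(v)\big)K(t,x,v,w)\dd w .
\end{equation}
The kernel $K$ is measurable and, for some $\Lambda\ge1$ and all values of its arguments,
\begin{equation}\label{ker}
\Lambda^{-1}|v-w|^{-n-2s}\le K(t,x,v,w)=K(t,x,w,v)\le\Lambda|v-w|^{-n-2s}.
\end{equation}
Such equations are linear models for the Boltzmann equation without cutoff. Solutions are understood in the weak sense of Definition~\ref{def}.

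\subsection{Earlier work}
For kinetic equations with rough second-order diffusion, the Harnack inequality was proved in \cite{GIMV}. For nonlocal elliptic and parabolic equations, local estimates involve the tail
\[
\tail(f;B_r(v_0))=r^{2s}\int_{\R^n\setminus B_r(v_0)}\frac{|f(w)|}{|w-v_0|^{n+2s}}\dd w ,
\]
which disappears from the Harnack inequality when the solution is globally nonnegative \cite{DKP,KW1}.

For \eqref{eq}, Imbert and Silvestre \cite{IS} proved a weak Harnack inequality and H\"older estimates for bounded solutions; see also \cite{Sto}. Ka\ss mann and Weidner \cite{KW2} then showed that the strong Harnack inequality fails, already for the fractional Laplacian. The work closest to ours is that of Anceschi, Palatucci and Piccinini \cite{APP}. Put
\[
\Nd=n(1+2s)+2s,\qquad \Ns=\Nd+n,\qquad p_*=\frac{\Nd}{2s},\qquad q_*=\frac{\Ns}{2s}.
\]
They prove an $L^2$-$L^\infty$ estimate when the tail lies in $L^p_{t,x}$ with $p>p_*$ and $h\in L^q$ with $q>q_*$, and they deduce a Harnack inequality with the same tail term. They also show that the estimate is false for $p\le p_*$. Loher \cite{Loh} obtains a Harnack inequality without tail when the equation holds for all velocities, for more general kernels but within a restricted class of solutions.

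Sharp two-sided bounds for the fundamental solution are due to Hou and Zhang \cite{HZ} for translation-invariant kernels, and to Grube \cite{Gru} for the fractional Laplacian in dimension one. Auscher and Niebel \cite{AN} have extended the upper bound to all kernels satisfying \eqref{ker}. For rough kernels, the only explicit lower bound we know of is the exponentially decaying one in \cite{Loh}, for $s>1/2$.

\subsection{Main results}
We abbreviate $\alpha=2s$, $\beta=n+2s$, $D=n(2+2s)$ and $\br\xi=1+|\xi|$. For $z=(t,x,v)$ and $z_0=(t_0,x_0,v_0)$, the group law and the dilations are
\[
z_0\circ z=(t_0+t,\;x_0+x+tv_0,\;v_0+v),\qquad \delta_rz=(r^\alpha t,\;r^{1+\alpha}x,\;rv).
\]
Let $Q_r=(-r^\alpha,0]\times B_{r^{1+\alpha}}\times B_r$ and $Q_r(z_0)=z_0\circ Q_r=U_r(z_0)\times B_r(v_0)$. Suprema and infima are essential ones, and constants depend only on $n,s,\Lambda$ unless otherwise stated.

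Two kernels appear in the statements. For $\tau>0$ set
\begin{gather*}
G(\tau,y)=\frac{\tau^{1+\alpha}}{(\tau^{1+1/\alpha}+|y|)^{\beta}},\qquad
H(\tau,y,w)=\tau^{-D/\alpha}\,\Phi\Big(\frac{y}{\tau^{1+1/\alpha}},\frac{w}{\tau^{1/\alpha}}\Big),\\
\text{where}\qquad \Phi=\int_0^1\Phi_\sigma\dd\sigma,\qquad \Phi_\sigma(x,v)=\br{(x,v)}^{-\beta}\br{x-\sigma v}^{-\beta}.
\end{gather*}
The function $H$ is the profile found in \cite{HZ}. On the cone $\mathcal C_r=\{(\tau,y):0<\tau<r^\alpha,\ |y|<r\tau\}$ we define, for nonnegative $F=F(t,x,v)$ and $g=g(t,x)$,
\begin{align*}
\bM_rF(z)&=\int_{\mathcal C_r}\int_{\R^n}\frac{G(\tau,y)}{(r+|w|)^{\beta}}\,F\big(z\circ(-\tau,-y,w)\big)\dd w\dd y\dd\tau,\\
\bI_rF(z)&=\int_{\mathcal C_r}\int_{B_r}H(\tau,y,w)\,F\big(z\circ(-\tau,-y,w)\big)\dd w\dd y\dd\tau,\\
\bP_rg(z)&=\int_{\mathcal C_r}G(\tau,y)\,g(t-\tau,x-\tau v-y)\dd y\dd\tau .
\end{align*}
The operator $\bM_r$ is a mean, in the sense that $\bM_r1$ is a positive constant independent of $r$. We call $z_0$ a Lebesgue point of $f$ if the average of $|f-f(z_0)|$ over $Q_\eps(z_0)$ tends to zero with $\eps$. Almost every point is one, by the differentiation theorem on homogeneous groups.

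\begin{theorem}\label{thm:mean}
There are $R_*>1$ and $C>0$ such that the following holds at every Lebesgue point $z_0$ of $f$.
\begin{enumerate}[\rm(i)]
\item If $f$ is a subsolution of \eqref{eq} and $Q_r(z_0)\subset\Omega$, then
\[
f(z_0)\le C\big(\bM_rf_+(z_0)+\bI_rh_+(z_0)\big).
\]
\item If $f$ is a supersolution of \eqref{eq}, $f\ge0$ in $U\times\R^n$, $h\ge0$ and $Q_{R_*r}(z_0)\subset\Omega$, then
\[
f(z_0)\ge C^{-1}\big(\bM_rf(z_0)+\bI_rh(z_0)\big).
\]
\end{enumerate}
\end{theorem}

Thus a nonnegative solution with $h=0$ satisfies $f\asymp\bM_rf$. No integrability of the tail is assumed beyond what is needed to write the equation. The statement is in the spirit of the two-sided potential estimates for elliptic equations in \cite{KM,KMS}.

We prove both parts by duality. For (i) we need a test function that has compact support in velocity and whose image under the adjoint operator is bounded away from its pole. A smooth cutoff does not have this property when $K$ is rough and $s\ge1/2$. We obtain one by adding an absorption term that blows up on a sphere. The velocities are then bounded, and this confines the test function to a cone. The construction is modelled on the obstacle-problem proof of the elliptic mean value theorem, due to Caffarelli; see \cite{BH}.

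By invariance, we may state the remaining results at unit scale.

\begin{theorem}\label{thm:bdd}
There is $\kappa_0\in(0,1/4)$ with the following property. Let $f$ be a subsolution of \eqref{eq} in $\Omega\supset Q_1$, let $0<\kappa\le\kappa_0$, and put
\[
S_\kappa=\sup_{Q_{3/4}}\Big(\bP_\kappa\big[\tail(f_+;B_{1/2})\big]+\bI_\kappa h_+\Big).
\]
Then
\begin{equation}\label{bdd}
\sup_{Q_{1/2}}f\le C\kappa^{-\Ns}\|f_+\|_{L^1(Q_1)}+CS_\kappa .
\end{equation}
In particular,
\begin{equation}\label{lor}
\sup_{Q_{1/2}}f\le C\Big(\|f_+\|_{L^1(Q_1)}+\|\tail(f_+;B_{1/2})\|_{L^{p_*,1}(U_1)}+\|h_+\|_{L^{q_*,1}(Q_1)}\Big).
\end{equation}
Conversely, if $f$ is a nonnegative solution and $h\ge0$, then $S_\kappa\le C\sup_{Q_{3/4}}f$.
\end{theorem}

So a nonnegative solution with $h\ge0$ is locally bounded if and only if the two potentials are. Estimate \eqref{bdd} contains \cite[Theorem 1.1]{APP}, with $L^1$ in place of $L^2$ and with an explicit interpolation exponent; see Remark~\ref{rem:recover}. The next result shows that the tail norm in \eqref{lor} cannot be weakened, whatever the kernel.

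\begin{theorem}\label{thm:sharp}
Let $K$ satisfy \eqref{ker} and let $\mathbb X$ be a rearrangement-invariant Banach function space on $U_1$. Suppose that, for some $A$,
\[
\sup_{Q_{1/2}}f\le A\big(\|f\|_{L^2(Q_1)}+\|\tail(f;B_{1/2})\|_{\mathbb X}\big)
\]
for all bounded nonnegative solutions of \eqref{eq} in $\R^{1+n}\times B_2$ with $h=0$. Then $\mathbb X\subset L^{p_*,1}(U_1)$.
\end{theorem}

We turn to the Harnack inequality. Let $z^-=(-2,0,0)$, $Q^-=Q_1(z^-)$ and $Q^+=Q_1$.

\begin{theorem}\label{thm:harnack}
There is $R>1$ such that the following holds for nonnegative solutions $f$ of \eqref{eq} with $h=0$ in $\Omega=U\times O\supset Q_R$.
\begin{enumerate}[\rm(i)]
\item One always has
\[
\sup_{Q^-}f\le C\inf_{Q^+}f+C\sup_{Q_{3/2}(z^-)}\bP_{2\kappa_0}\big[\tail(f;B_1)\big],
\]
and the last term is at most $C\|\tail(f;B_1)\|_{L^{p_*,1}(U_2(z^-))}$.
\item If $\Omega=I\times\R^{2n}$ for an interval $I$, then $f(z)\le Cf(z')$ for all Lebesgue points $z,z'\in(-3,0]\times B_1\times B_1$ with $t\le t'$. In particular $\sup_{Q^-}f\le C\inf_{Q^+}f$.
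\item If $n=1$ and $O=\R$, then $\sup_{Q^-}f\le C\inf_{Q^+}f$.
\item If $O$ is bounded, or if $n\ge2$ and $U$ is bounded, then for every $K$ the ratio $\sup_{Q^-}f/\inf_{Q^+}f$ is unbounded as $f$ ranges over such solutions.
\end{enumerate}
\end{theorem}

Part (ii) needs no growth condition and no waiting time. The absence of a waiting time for global solutions was found in the parabolic case by Liao and Weidner \cite{LW}; here the order $t\le t'$ is necessary (Remark~\ref{rem:order}). The first case of (iv) extends \cite{KW2} to all kernels. The second shows that, for $n\ge2$, an inequality like the one in \cite{Loh} cannot hold for all weak solutions. The reason is that a fast beam of particles acts as a source concentrated on a line in the $x$-space, and a line is a singular set precisely when $n\ge2$.

All these results rest on the following theorem.

\begin{theorem}\label{thm:kernel}
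The fundamental solution $\Gamma$ of \eqref{eq} is continuous on $\{t>t'\}$, and there
\[
C^{-1}H(z'^{-1}\circ z)\le\Gamma(z;z')\le C\,H(z'^{-1}\circ z).
\]
\end{theorem}

The upper bound is the theorem of Auscher and Niebel \cite{AN}, and only the lower bound is new. We include a short proof of the upper bound because we need an intermediate estimate from it. Like theirs, it combines Meyer's decomposition with Davies' method. That two large jumps produce the profile $\Phi$ was observed in \cite{HZ}. We use the pointwise bounds \eqref{ker} throughout, so the more singular kernels allowed in \cite{IS} are not covered.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects definitions and quoted results. Theorem~\ref{thm:kernel} is proved in Section~\ref{sec:kernel}, and Theorems~\ref{thm:mean} and~\ref{thm:bdd} in Section~\ref{sec:mean}. Section~\ref{sec:harnack} contains the positive parts of Theorem~\ref{thm:harnack}, and Section~\ref{sec:sharp} the counterexamples.

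\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic tools}
We write $Y=\partial_t+v\cdot\nabla_x$, $X=(x,v)$ and $\theta_\tau X=(x+\tau v,v)$. Thus $z'^{-1}\circ z=(t-t',X-\theta_{t-t'}X')$, and $\|\theta_\tau\|\le2$ for $|\tau|\le1$. Let $J(v)=\br v^{-\beta}$; the convolution $J*f$ is taken in velocity. The form associated with $-\Lc$ is
\[
\Ec(f,\phi)=\frac12\iint\big(f(v)-f(w)\big)\big(\phi(v)-\phi(w)\big)K\dd v\dd w .
\]

\begin{defn}\label{def}
Let $h\in L^1_{\rm loc}(\Omega)$. A function $f\in L^2_{\rm loc}(U;H^s_{\rm loc}(O))$ with $Jf\in L^1_{\rm loc}(U;L^1(\R^n))$ is a \emph{subsolution} of \eqref{eq} if
\[
-\int fY\phi\dd z+\int\Ec(f,\phi)\dd x\dd t\le\int h\phi\dd z\qquad\text{for all }0\le\phi\in C_c^\infty(\Omega).
\]
It is a \emph{supersolution} if the reverse inequality holds, and a \emph{solution} if both hold. ``Nonnegative'' always means nonnegative in $U\times\R^n$.
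\end{defn}

This includes the class used in \cite{APP}. The family of equations \eqref{eq}--\eqref{ker} is invariant under left translations and dilations, and Theorem~\ref{thm:mean} is compatible with both. The reflection $\check F(t,x,v)=F(-t,-x,v)$ turns the adjoint operator $-Y-\Lc$ into $Y-\check\Lc$, whose kernel $\check K$ again satisfies \eqref{ker}.

For $\sigma\in[0,1]$ let $\mu_\sigma$ be the image of $J(a)\dd a$ under $a\mapsto(\sigma a,a)\in\R^{2n}$. Note that
\begin{equation}\label{Gbasic}
G(\tau,y)=\tau^{1-p_*}J\big(y/\tau^{1+1/\alpha}\big),\qquad\text{so that}\qquad G\le\tau^{1-p_*},\quad\int G(\tau,y)\dd y=C .
\end{equation}

\begin{lemma}\label{lem:conv}
The following estimates hold.
\begin{enumerate}[\rm(a)]
\item $\int J(a)J(x+\eps a)\dd a\le CJ(x)$ for $|\eps|\le1$. Hence $G(\tau_1,\cdot)*G(\tau_2,\cdot)\le CG(\tau_1+\tau_2,\cdot)$.
\item $\Phi_\sigma*\mu_\tau\le C(\Phi_\sigma+\Phi_\tau)$ for $\sigma,\tau\in[0,1]$.
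\item $\int H(\tau,y,w)\dd w\le CG(\tau,y)$, and $\iint_{|w|\ge d}H(\tau,y,w)\dd y\dd w\le C\tau d^{-\alpha}$ for $d>0$.
\item $\int_{B_2}H(\tau,y,w)\dd w\ge cG(\tau,y)$ on $\mathcal C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $|x|\ge1$ and $\eps\ne0$. Where $|\eps a|\le|x|/2$ we have $J(x+\eps a)\le CJ(x)$. Elsewhere $J(a)\le C|\eps|^\beta J(x)$, while $\int J(x+\eps a)\dd a=C|\eps|^{-n}$. The second claim follows by scaling.

(b) We have
\[
\Phi_\sigma*\mu_\tau(X)=\int J(a)\,\br{X-(\tau a,a)}^{-\beta}J\big(x-\sigma v+(\sigma-\tau)a\big)\dd a .
\]
Where $|a|\le|X|/4$, the middle factor is at most $C\br X^{-\beta}$, and (a) gives $C\Phi_\sigma$. Elsewhere $J(a)\le C\br X^{-\beta}$. With $b=v-a$, the other two factors are at most $J(b)J(x-\tau v-(\sigma-\tau)b)$, and (a) gives $C\Phi_\tau$.

(c) By scaling, this follows from $\Phi_\sigma\le J(v)J(x-\sigma v)$ and (a).

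(d) With $L=\tau^{-1/\alpha}\ge1$, we must show $\int_{B_{2L}}\Phi(x,v)\dd v\ge cJ(x)$ for $|x|<L$. If $\sigma>2/3$ and $|v-x/\sigma|<1/2$, then $|v|<2L$ and $\Phi_\sigma(x,v)\ge cJ(x)$.
\end{proof}

\subsection{Auxiliary results}
We separate the gain term of the large jumps by setting
\[
\Jc f(v)=\int_{|w-v|>1}f(w)K\dd w,\qquad \Lc^\flat=\Lc-\Jc .
\]
The form $\Ec^\flat$ of $-\Lc^\flat$ is the part of $\Ec$ with $|v-w|\le1$, plus $\int(\Jc1)f\phi\dd v$. Moreover $0\le\Jc f\le CJ*f$ for $f\ge0$. From now on $V=V(v)$ denotes a bounded nonnegative potential.

We use the following result of Auscher, Imbert and Niebel \cite{AIN1}, \cite[Sections 2--3]{AIN2}. Let $\mathcal A$ be $\Lc-V$ or $\Lc^\flat-V$. On a bounded time interval, the problem $Yu=\mathcal Au+g$ with initial datum in $L^2$ and $g\in L^2_{t,x}H^{-s}_v$ has a unique solution $u\in L^2_{t,x}H^s_v$, which we call an \emph{energy solution}. It belongs to $C_tL^2$, it satisfies the energy identity, and it is given by Duhamel's formula in terms of an evolution family. The adjoint family solves the backward problem.

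Mollification in $(t,x)$ commutes with $Y$, so one may test with $u_-$ and with $(u-k)_+$ for $k\ge0$. It follows that the evolution operators and their adjoints preserve positivity and are contractions on $L^1$ and $L^\infty$; the details are in \cite[Section 3.1]{AN}.

The next statement is \cite[Theorems 1.5 and 1.6]{IS}, specialized to \eqref{ker} and rescaled.

\begin{theorem}\label{thm:IS}
There are $\gamma,r_0\in(0,1)$, $\zeta>0$ and $\bar R>1$ with the following properties. Let $u$ be a bounded energy solution of $Yu=\Lc u+g$.
\begin{enumerate}[\rm(a)]
\item If $g$ is bounded in $Q_r(z_0)$, then $u$ is continuous there and, for $0<\eps\le1$ and $z\in Q_{\eps r}(z_0)$,
\[
|u(z)-u(z_0)|\le C\eps^\gamma\big(\|u\|_{L^\infty(U_r(z_0)\times\R^n)}+r^\alpha\|g\|_{L^\infty(Q_r(z_0))}\big).
\]
\item If $u\ge0$, and $g\ge0$ in $(-2,0]\times B_{\bar R^{1+\alpha}}\times B_{\bar R}$, then
\[
\|u\|_{L^\zeta((-1,-1+r_0^\alpha]\times B_{r_0^{1+\alpha}}\times B_{r_0})}\le C\inf_{Q_{r_0}}u .
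\]
\end{enumerate}
\end{theorem}

\subsection{The fundamental solution}

\begin{lemma}\label{lem:exist}
The evolution families of $\Lc-V$ and $\Lc^\flat-V$ have kernels $\Gamma^V(z;z')$ and $\Gamma^{\flat,V}(z;z')$, which are continuous for $t>t'$. They solve the equation in $z$ and the adjoint equation in $z'$, they satisfy the Chapman--Kolmogorov identity, and their integrals in $X$ and in $X'$ are at most $1$. They decrease when $V$ increases, and, omitting the superscript when $V=0$,
\[
0\le\Gamma^{\flat,V}\le\Gamma^V\le\Gamma\le C(t-t')^{-D/\alpha}.
\]
\end{lemma}

\begin{proof}
The order relations between the evolution operators follow from positivity and Duhamel's formula. Let $u\ge0$ solve $Yu=\Lc u$ for $0<t<T$, with bounded initial datum of mass $1$. Then $A=\sup_{0<t<T}t^{D/\alpha}\|u(t)\|_\infty$ is finite. Theorem~\ref{thm:IS}(a) with $r^\alpha=t_0/2$, averaged over $Q_{\eps r}(z_0)$, gives
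\[
u(z_0)\le C(\eps r)^{-D}+C\eps^\gamma A\,t_0^{-D/\alpha}.
\]
For small $\eps$ this yields $A\le C$.

All the families therefore map $L^1$ to $L^\infty$, with H\"older continuous images by Theorem~\ref{thm:IS}(a), since $\Jc$ and $V$ only add bounded sources. For fixed $z$, let the kernel be the function of $X'$ that represents the functional $u(t')\mapsto u(z)$ on $L^1$. It is locally H\"older continuous in $z$ with values in $L^\infty$. By the evolution property it solves the adjoint equation, so it is continuous in $z'$ as well. The remaining claims are restatements of properties of the operators.
\end{proof}

We extend all kernels, and $H$, by zero to nonpositive time differences.

\section{Sharp bounds for the fundamental solution}\label{sec:kernel}

On the time interval $[0,1]$ it is convenient to remove the free transport. For any of the kernels above we write
\[
\widetilde\Gamma_{t,t'}(\xi,\eta)=\Gamma(t,\theta_{t-1}\xi;\,t',\theta_{t'-1}\eta).
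\]
In these variables the operator $J*$, applied at time $t$, is the convolution with $\mu_{1-t}$.

\subsection{The upper bound}

\begin{lemma}\label{lem:small}
There is $R_0\ge1$ such that, if $0<\tau=t-t'\le1$ and $d=|X-\theta_\tau X'|\ge R_0$, then $\Gamma^\flat(z;z')\le C\tau e^{-d}$.
\end{lemma}

\begin{proof}
Take $t'=0$. For $\lambda>0$ and $0\le\sigma\le\tau$ let
\[
\omega(\sigma,\xi)=\exp\big(\lambda\min\{|\theta_{\tau-\sigma}\xi-\theta_\tau X'|,d\}\big).
\]
Then $Y\omega=0$, and $\log\omega$ is $2\lambda$-Lipschitz in velocity. Hence, for $|v-w|\le1$,
\[
(\omega(v)-\omega(w))^2\le e^{2\lambda}|v-w|^2\omega(v)\omega(w).
\]
Let $Yu=\Lc^\flat u$. We combine the energy identity for $\omega u$ with
\[
\big(u(v)-u(w)\big)\big(\omega^2u(v)-\omega^2u(w)\big)\ge-u(v)u(w)\big(\omega(v)-\omega(w)\big)^2
\]
and obtain $\|\omega u(\tau)\|_2\le\exp(C\tau e^{2\lambda})\|\omega u(0)\|_2$. Choose $u(0)=\one_{B_\eps(X')}$ with $\eps\le1/2$. Then the mean of $\Gamma^\flat(\tau,\cdot\,;0,\cdot)$ over $B_\eps(X)\times B_\eps(X')$ is at most $C\eps^{-2n}\exp(-\lambda(d-2)+C\tau e^{2\lambda})$.

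By Lemma~\ref{lem:exist} and Theorem~\ref{thm:IS}(a), applied in each variable with $r^\alpha=\tau/2$, the oscillation of the kernel on this set is at most $C\tau^{-A}\eps^{\gamma'}$, where $A=(D+\gamma)/\alpha$ and $\gamma'=\gamma/(1+\alpha)$. Therefore
\[
\Gamma^\flat(z;z')\le C\tau^{-A}\eps^{\gamma'}+C\eps^{-2n}\exp\big(-\lambda(d-2)+C\tau e^{2\lambda}\big).
\]
Take $\eps=\frac12(\tau^{A+1}e^{-d})^{1/\gamma'}$ and $\lambda=1+2n/\gamma'+\frac12\log(1/\tau)$. Both terms are then at most $C\tau e^{-d}$, provided $d\ge R_0:=4+4n(A+1)/\gamma'$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:kernel}]
By scaling it suffices to prove $\widetilde\Gamma_{1,0}(\xi,\eta)\le C\Phi(\xi-\eta)$. Let $E(\xi)=e^{-|\xi|/4}$. Lemmas~\ref{lem:exist} and~\ref{lem:small} give
\begin{gather}
\widetilde\Gamma^\flat_{t,t'}(\xi,\eta)\le C(t-t')^{-D/\alpha}E(\xi-\eta),\label{long}\\
\int\widetilde\Gamma^\flat_{t,t'}(\xi,\eta)e^{|\xi-\eta|/4}\dd\xi+\int\widetilde\Gamma^\flat_{t,t'}(\xi,\eta)e^{|\xi-\eta|/4}\dd\eta\le C.\label{short}
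\end{gather}
Since $\Lc=\Lc^\flat+\Jc$, iterating Duhamel's formula yields, in the sense of composition of operators,
\[
\widetilde\Gamma_{1,0}\le\sum_{k\ge0}C^k\int_{0<t_1<\dots<t_k<1}\widetilde\Gamma^\flat_{1,t_k}\,\mu_{1-t_k}\,\widetilde\Gamma^\flat_{t_k,t_{k-1}}\cdots\mu_{1-t_1}\,\widetilde\Gamma^\flat_{t_1,0}\dd t_1\cdots\dd t_k .
\]
One of the $k+1$ time intervals has length at least $1/(k+1)$. We use \eqref{long} on it and work outwards in both directions. Suppose $F>0$ and $\log F$ is $\frac14$-Lipschitz. Then $F*\mu_\sigma$ has the same property, and by \eqref{short} the composition of $F(\xi-\eta)$ with $\widetilde\Gamma^\flat$, on either side, is at most $CF(\xi-\eta)$. So the integrand is at most $C^{k+1}(k+1)^{D/\alpha}E*\mu_{1-t_1}*\dots*\mu_{1-t_k}$, which is symmetric in the $t_i$. With $\mu=\int_0^1\mu_\sigma\dd\sigma$, we get
\[
\widetilde\Gamma_{1,0}(\xi,\eta)\le\sum_{k\ge0}\frac{C^{k+1}}{k!}\,E*\mu^{*k}(\xi-\eta).
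\]
Finally $E\le C\Phi$, and $\Phi*\mu\le C\Phi$ by Lemma~\ref{lem:conv}(b).
\end{proof}

\subsection{The lower bound}
For the local theory we need a lower bound that is unaffected by absorption at distant velocities. In this subsection $(\tau,y,w)=z'^{-1}\circ z$, and no constant depends on $V$.

\begin{lemma}\label{lem:near}
If $V=0$ in $B_{\bar R}(v')$, $0<\tau\le1$, $|y|<r_0\tau^{1+1/\alpha}$ and $|w|<r_0\tau^{1/\alpha}$, then $\Gamma^V(z;z')\ge c\tau^{-D/\alpha}$.
\end{lemma}

\begin{proof}
We first claim that there is $t_1\in(0,1]$ such that, if $V=0$ in $B_r$,
\begin{equation}\label{survive}
\int_{B_{r^{1+\alpha}}\times B_r}\Gamma^V(t,X;0)\dd X\ge\frac12\qquad\text{for }0<t\le t_1r^\alpha .
\end{equation}
Take $r=1$, and fix $\chi\in C_c^\infty(B_1\times B_1)$ with $0\le\chi\le1$ and $\chi(0)=1$. By reflection and time translation, it suffices to show $u(t,0,0)\ge1/2$ for the solution of $Yu=\Lc u-Vu$ with $u(0)=\chi$. For $t<0$ put $u=\chi$ and redefine $K=|v-w|^{-\beta}$. The extended function is an energy solution with $0\le u\le1$, and its source is bounded by $C$ where $|v|<1$. Theorem~\ref{thm:IS}(a) at $(t,0,0)$ gives $|u(t,0,0)-1|\le Ct^{\gamma/\alpha}$, which proves the claim.

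By invariance we may now take $z'=(-1,0,0)$ and $\tau=1$. Apply Theorem~\ref{thm:IS}(b) to $\int\Gamma^V(\cdot\,;z'')\psi(z'')\dd z''$, where $\psi$ is a bounded probability density concentrating at $z'$. By Fatou's lemma and continuity, its conclusion holds for $\Gamma^V(\cdot\,;z')$. For $t+1\in(t_1r_0^\alpha/2,t_1r_0^\alpha)$ this function is bounded by $C$, and it has mass at least $1/2$ in $B_{r_0^{1+\alpha}}\times B_{r_0}$ by \eqref{survive}. Its $L^\zeta$ norm is therefore at least $c$, and so $\Gamma^V(\cdot\,;z')\ge c$ in $Q_{r_0}$.
\end{proof}

With $c_0=1/(2\Lambda)$ and $a_0=c_0\|J\|_{L^1}$, the kernel $K'=K-c_0J(v-w)$ satisfies \eqref{ker} with $2\Lambda$ in place of $\Lambda$, and
\begin{equation}\label{split}
\Lc f=\Lc'f-a_0f+c_0J*f .
\end{equation}

\begin{prop}\label{prop:lower}
There is $R_1>1$ such that $\Gamma^V(z;z')\ge cH(\tau,y,w)$ whenever $\tau>0$ and $V$ vanishes in the ball of centre $v'$ and radius $R_1(\tau^{1/\alpha}+|w|+|y|/\tau)$.
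\end{prop}

The case $V=0$ completes the proof of Theorem~\ref{thm:kernel}.

\begin{proof}
Normalize $z'=0$ and $z=(1,X)$, so that $V=0$ in $B_{R_1\br X}$. Let $\Gamma'$ be the kernel of $\Lc'-V$. By \eqref{split} and Duhamel's formula,
\[
\widetilde\Gamma^V_{1,0}\ge c\iint_{0<t_1<t_2<1,\ t_2-t_1\ge1/3}\widetilde\Gamma'_{1,t_2}\,\mu_{\sigma_2}\,\widetilde\Gamma'_{t_2,t_1}\,\mu_{\sigma_1}\,\widetilde\Gamma'_{t_1,0}\dd t_1\dd t_2,\qquad\sigma_i=1-t_i .
\]
At the point $(X,0)$ the integrand equals
\[
\int\widetilde\Gamma'_{1,t_2}(X,\xi)\,J(b)\,\widetilde\Gamma'_{t_2,t_1}\big(\xi-(\sigma_2b,b),\,\eta+(\sigma_1a,a)\big)\,J(a)\,\widetilde\Gamma'_{t_1,0}(\eta,0)\dd\xi\dd\eta\dd a\dd b .
\]
For a small $\eps_0>0$, restrict this integral to
\[
|\xi-X|\le\eps_0,\qquad|\eta|\le\eps_0,\qquad|X-(\sigma_1a+\sigma_2b,\,a+b)|\le2\eps_0 .
\]
The last condition defines a set of pairs $(a,b)$ of measure at least $c$, since the Jacobian is $|\sigma_1-\sigma_2|^n\le1$. As $|\sigma_1-\sigma_2|\ge1/3$, on this set
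\[
\br a\le C\br{x-\sigma_2v}\le C\br X,\qquad\br b\le C\br{x-\sigma_1v}.
\]
All the velocities at which $\widetilde\Gamma'$ is evaluated are thus bounded by $C\br X$, and Lemma~\ref{lem:near} applies if $R_1$ is large. The two arguments of the middle kernel differ by at most $4\eps_0$, so that kernel is at least $c$ when $\eps_0$ is small. The lemma also shows that the integrals of the outer kernels in $\xi$ and in $\eta$ are at least $c$. By symmetry in $\sigma_1$ and $\sigma_2$,
\[
\Gamma^V(z;0)\ge c\iint_{[0,1]^2\cap\{|\sigma_1-\sigma_2|\ge1/3\}}J(x-\sigma_1v)J(x-\sigma_2v)\dd\sigma_1\dd\sigma_2 .
\]
For each $\sigma_1$ the admissible $\sigma_2$ form a set of measure at least $1/3$, and $J(x-\sigma_2v)\ge c\br X^{-\beta}$. The right-hand side is therefore at least $c\Phi(X)$.
\end{proof}

By reflection, Theorem~\ref{thm:kernel} can also be written as
\begin{equation}\label{back}
\Gamma\big(z;z\circ(-\tau,-y,w)\big)\asymp H(\tau,y,w).
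\end{equation}

\section{Mean value inequalities and local boundedness}\label{sec:mean}

\subsection{Duality and finite speed of propagation}

\begin{lemma}\label{lem:dual}
Let $\varphi\ge0$ and $g$ be bounded with compact support in $\Omega$, and let $\varphi\in L^2_{t,x}H^s_v$.
\begin{enumerate}[\rm(a)]
\item If $(-Y-\Lc)\varphi\le g$ in $\mathcal D'(\R^{1+2n})$ and $f$ is a nonnegative supersolution, then $\int h\varphi\le\int fg$.
\item If $(-Y-\Lc^\flat)\varphi=g$ in $\mathcal D'(\R^{1+2n})$, the set $\supp\varphi+\{(0,0)\}\times\overline{B_1}$ lies in $\Omega$, and $f$ is a subsolution, then $\int fg\le\int\varphi\,(\Jc f+h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_j(z)=\int\rho_j(z')F(z'\circ z)\dd z'$, where $\rho_j\ge0$ is a smooth, compactly supported approximate identity. Left translations commute with $Y$, and they act isometrically and strongly continuously on $L^2_{t,x}H^{\pm s}_v$. For large $j$ we have $0\le\varphi_j\in C_c^\infty(\Omega)$. Also $\varphi_j\to\varphi$ in $L^2_{t,x}H^s_v$, and boundedly almost everywhere along a subsequence. Let $\chi\in C_c^\infty(\Omega)$, $0\le\chi\le1$, equal $1$ near the compact sets in the statement. Then $\chi f\in L^2_{t,x}H^s_v$.

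(a) We have $-Y\varphi_j\le(\Lc\varphi+g)_j$. Also $\Ec((1-\chi)f,\varphi_j)\le0$, because the two functions are nonnegative and have disjoint supports. Testing with $\varphi_j$ gives
\[
\int h\varphi_j\le\big\langle(\Lc\varphi+g)_j,\chi f\big\rangle+\int\Ec(\chi f,\varphi_j)\dd x\dd t ,
\]
and the right-hand side tends to $\int fg$.

(b) Now $\Ec(f,\varphi_j)=\Ec^\flat(\chi f,\varphi_j)-\int\varphi_j\Jc f\dd v$, so that
\[
\big\langle(\Lc^\flat\varphi+g)_j,\chi f\big\rangle+\int\Ec^\flat(\chi f,\varphi_j)\dd x\dd t\le\int\varphi_j(\Jc f+h).
\]
Since $\Jc f+h\in L^1_{\rm loc}(\Omega)$, we may let $j\to\infty$.
\end{proof}

We build the test functions forward in time and reflect them afterwards. For small $\eps>0$, let $\psi_\eps$ be the uniform probability density on $(\eps^\alpha,2\eps^\alpha)\times B_{\eps^{1+\alpha}}\times B_\eps$. If $0$ is a Lebesgue point of $f$, then $\int f\check\psi_\eps\to f(0)$.

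\begin{lemma}\label{lem:cone}
Let $\ell\ge1$. Suppose that $0\le\varphi\in L^1\cap L^2_{t,x}H^s_v$ on $\{t<T\}$ vanishes for $t<0$ and for $|v|>\ell$. If $(Y-\Lc)\varphi\le\psi_\eps$ or $(Y-\Lc^\flat)\varphi\le\psi_\eps$ in the sense of distributions, then $\varphi=0$ for $|x|>\ell t$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. Let $\Theta$ be smooth, bounded and nondecreasing, with zero set $(-\infty,0]$. Let $\eta(t)\ge0$ be smooth, nonincreasing for $t\ge0$, and zero near $T$. Let $0\le\chi(v)\le1$ be a cutoff equal to $1$ on $\overline{B_\ell}$. We test with $\eta(t)\Theta(x\cdot e-\ell t)\chi(v)$; a further cutoff in $x$ can be removed because $\varphi\in L^1$ and $|v|\le\ell$. Both $\Ec(\varphi,\chi)$ and $\Ec^\flat(\varphi,\chi)$ are nonnegative, $Y\Theta=(v\cdot e-\ell)\Theta'\le0$ on $\supp\varphi$, and $\Theta\psi_\eps=0$. Hence $\int(-\eta')\Theta\varphi\le0$. As $\eta$ and $e$ are arbitrary, the claim follows.
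\end{proof}

\subsection{The upper mean value inequality}
The following lemma is the main step. Let $R_0$ be as in Lemma~\ref{lem:small}.

\begin{lemma}\label{lem:barrier}
Let $\ell=2R_0+2$. For every small $\eps$ there are bounded functions $\varphi\in L^2_{t,x}H^s_v$ and $W$ such that
\[
(Y-\Lc^\flat)\varphi=\psi_\eps-W\ \text{ in }\mathcal D'(\R^{1+2n}),\qquad0\le\varphi\le CH,\qquad0\le W\le C,
\]
with $C$ independent of $\eps$. Both are supported in $\{\eps^\alpha\le t\le1/2,\ |x|\le\ell t\}$, with $|v|\le\ell$ on $\supp\varphi$ and $|v|\le\ell+1$ on $\supp W$.
\end{lemma}

\begin{proof}
\emph{Step 1: approximation.} Put $r_{-1}=R_0+1$ and $r_j=\ell-2^{-j}$ for $j\ge0$. Let $\lambda_j=A4^j$, with $A\ge1$ to be chosen. For $m\ge0$ define
\[
V_m=0\ \text{ if }|v|<r_0,\qquad V_m=\lambda_j\ \text{ if }r_j\le|v|<r_{j+1},\ 0\le j<m,\qquad V_m=\lambda_m\ \text{ if }|v|\ge r_m ,
\]
where $r_0=\ell-1$ in this proof. For $t\le1$ let $\varphi_m=\int\Gamma^{\flat,V_m}(\cdot\,;z')\psi_\eps(z')\dd z'$. Then $\|\varphi_m(t)\|_{L^1}\le1$, and $\varphi_m$ decreases with $m$. By Theorem~\ref{thm:kernel},
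\[
\psi_\eps(z')\le C\eps^{-\alpha}\one_{(\eps^\alpha,2\eps^\alpha)}(t')\,\Gamma(z';0).
\]
The Chapman--Kolmogorov identity therefore gives $\varphi_m\le C\Gamma(\cdot\,;0)\le CH$. Set
\[
a_j=\sup\{\varphi_m(z):t\le1,\ |v|\ge r_j\}.
\]
By Lemma~\ref{lem:small}, $a_0\le a_{-1}\le C_1$ for some $C_1\ge1$ independent of $A$, $m$ and $\eps$.

\emph{Step 2: decay across the shells.} We claim that, for a suitable $A$,
\begin{equation}\label{decay}
a_j\le C_14^{-j}\qquad\text{for }-1\le j\le m+1 .
\end{equation}
Assume this up to some $j$ with $0\le j\le m$. Since $V_m\ge\lambda_j$ for $|v|\ge r_j$,
\[
(Y-\Lc^\flat+\lambda_j)\varphi_m\le\psi_\eps+\lambda_j\varphi_m\one_{\{|v|<r_j\}}.
\]
Hence, with $\tau=t-t'$,
\[
\varphi_m(z)\le\int e^{-\lambda_j\tau}\,\Gamma^\flat(z;z')\big(\psi_\eps+\lambda_j\varphi_m\one_{\{|v'|<r_j\}}\big)(z')\dd z'.
\]
Let $|v|\ge r_{j+1}$. If $|v'|<r_{-1}$, then $|v-v'|\ge R_0$, so $\Gamma^\flat\le C\tau$ by Lemma~\ref{lem:small}. This region, which contains $\supp\psi_\eps$, contributes at most
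\[
C\sup_{\tau>0}\tau e^{-\lambda_j\tau}+C\lambda_j\int_0^\infty\tau e^{-\lambda_j\tau}\dd\tau\le\frac C{\lambda_j}.
\]
On the shell $r_{i-1}\le|v'|<r_i$, with $0\le i\le j$, we have $\varphi_m\le a_{i-1}$ and $|v-v'|\ge2^{-i-1}$. By the upper bound for $\Gamma$ and Lemma~\ref{lem:conv}(c), the integral of $\Gamma^\flat$ in $X'$ over this shell is at most $C\tau2^{i\alpha}$. The shell thus contributes at most $C2^{i\alpha}a_{i-1}/\lambda_j$. Since $\alpha<2$,
\[
a_{j+1}\le\frac C{A4^j}\Big(1+C_1\sum_{i\ge0}2^{i\alpha}4^{1-i}\Big)\le\frac{C_2C_1}{A4^j},
\]
with $C_2\ge1$ independent of $A$. The choice $A=4C_2$ proves \eqref{decay}.

\emph{Step 3: the limit.} By \eqref{decay}, $0\le V_m\varphi_m\le AC_1$, and $\varphi_\infty=\lim_m\varphi_m$ vanishes for $|v|\ge\ell$. For fixed $\eps$, the energy identity bounds $\varphi_m$ in $L^2_{t,x}H^s_v$. If $W_\infty$ is a weak-$*$ limit of $V_m\varphi_m$, then $(Y-\Lc^\flat)\varphi_\infty=\psi_\eps-W_\infty$ for $t<1$. By Lemma~\ref{lem:cone}, $\varphi_\infty=0$ for $|x|>\ell t$.

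Let $\eta(t)$ be smooth and nonincreasing, equal to $1$ for $t\le1/4$ and to $0$ for $t\ge1/2$. Put $\varphi=\eta\varphi_\infty$ and $W=\eta W_\infty-\eta'\varphi_\infty$. Since $H\le C$ for $t\ge1/4$, we have $0\le W\le C$. The support of $W$ is read off from the equation, because $\Lc^\flat$ has range $1$ in velocity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}{\rm(i)}]
By invariance we may take $z_0=0$ and $r=\ell+2$. Apply Lemma~\ref{lem:barrier} to $\check K$, and use $\check\varphi$ in Lemma~\ref{lem:dual}(b). This gives
\[
\int f\check\psi_\eps\le\int f_+\check W+\int\check\varphi\,(\Jc f_++h_+).
\]
On $\supp W$ we have $G(t,x)\ge ct^{1-n}\ge c$, so the first term is at most $C\bM_rf_+(0)$. For $|v|\le\ell$ we have $\Jc f_+(v)\le C\int(r+|w|)^{-\beta}f_+(w)\dd w$. Together with $\varphi\le CH$ and Lemma~\ref{lem:conv}(c), this bounds the second term by $C\bM_rf_+(0)+C\bI_rh_+(0)$. It remains to let $\eps\to0$.
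\end{proof}

\subsection{The lower mean value inequality}
Let $R_1$ be the constant of Proposition~\ref{prop:lower} for the ellipticity constant $2\Lambda$.

\begin{prop}\label{prop:super}
Let $L\ge1$, $\ell=3R_1L+1$ and $D_L=\{0<t<1,\ |x|<Lt,\ |v|<L\}$. Let $f$ be a nonnegative supersolution with $h\ge0$ in $\Omega\supset(-2,0]\times B_{2\ell}\times B_{2\ell}$, and let $0$ be a Lebesgue point of $f$. Then
\[
\int_{D_L}H\,\big(\check h+J*\check f\,\big)\dd z\le Cf(0),
\]
with $C$ independent of $L$.
\end{prop}

\begin{proof}
By \eqref{split}, $e^{a_0t}f$ is a supersolution for the kernel $K'$ with source $e^{a_0t}(h+c_0J*f)$. It therefore suffices to prove $\int_{D_L}H\check h\le Cf(0)$ for kernels with ellipticity constant $2\Lambda$.

Let $V_m=m\one_{\{|v|\ge\ell\}}$, and let $\varphi_m=\int\Gamma^{V_m}(\cdot\,;z')\psi_\eps(z')\dd z'$ for $t<2$, where $\Gamma^{V_m}$ is built from $\check K$. For fixed $\eps$, the energy identity bounds $\varphi_m$ in $L^2_{t,x}H^s_v$ and also bounds $\int V_m\varphi_m^2$. So the decreasing limit $\varphi^\eps$ lies in $L^2_{t,x}H^s_v$, vanishes for $|v|\ge\ell$, and satisfies $(Y-\check\Lc)\varphi^\eps\le\psi_\eps$. By Lemma~\ref{lem:cone} it vanishes for $|x|>\ell t$.

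Multiply $\varphi^\eps$ by a nonincreasing cutoff in time, equal to $1$ for $t\le1$ and to $0$ for $t\ge3/2$. This preserves the differential inequality, and Lemma~\ref{lem:dual}(a) gives
\[
\int_{D_L}\varphi^\eps\check h\le\int f\check\psi_\eps .
\]
Fix $z\in D_L$. For all $z'$ close enough to $0$, Proposition~\ref{prop:lower} applies to the pair $(z,z')$ and to every $V_m$. Hence $\liminf_{\eps\to0}\varphi^\eps(z)\ge cH(z)$, and Fatou's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}{\rm(ii)}]
Take $z_0=0$, $r=1$, $L=2$ and $R_*=\max\{2\ell,2^{1/\alpha}\}$. Then $D_2\supset\mathcal C_1\times B_2$, so the term with $h$ in Proposition~\ref{prop:super} dominates $\bI_1h(0)$. For $|v|<2$ we have $J*f(v)\ge c\int J(w)f(w)\dd w$. By Lemma~\ref{lem:conv}(d), the other term dominates $c\,\bM_1f(0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bdd}}
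Fix an integer $k>p_*$ and put $\rho_j=\frac12+\frac j{4k}$ for $0\le j\le k$. Choose $\kappa_0<1/4$ so small that
\[
Q_{\kappa_0}(z)\subset Q_{\rho_{j+1}}\ \text{ for }z\in Q_{\rho_j},\ j<k,\qquad Q_{R_*\kappa_0}(z)\subset Q_1\ \text{ for }z\in Q_{3/4}.
\]
For $z\in Q_{3/4}$, let $T_\kappa(z)$ be the part of the integral $\bM_\kappa f_+(z)$ in which $|w|\ge1/(4k)$ and $|v+w|\ge1/2$. Put $\Sigma=\sup_{Q_{3/4}}(T_\kappa+\bI_\kappa h_+)$. By Theorem~\ref{thm:mean}(i),
\[
f_+\le C\,\bM_\kappa\big(f_+\one_{Q_{\rho_{j+1}}}\big)+C\Sigma\qquad\text{a.e. in }Q_{\rho_j}.
\]
Since $\bM_\kappa1=C$, iteration gives $f_+\le C\bM_\kappa^k(f_+\one_{Q_1})+C\Sigma$ in $Q_{1/2}$.

The operator $\bM_\kappa$ is a convolution on a unimodular group. By \eqref{Gbasic} and $k>p_*$, its kernel belongs to $L^{k/(k-1)}$, with norm $C\kappa^{-\Ns/k}$. Young's inequality, applied $k$ times, shows that $\bM_\kappa^k$ maps $L^1$ to $L^\infty$ with norm at most $C\kappa^{-\Ns}$. Thus
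\begin{equation}\label{iter}
\sup_{Q_{1/2}}f\le C\kappa^{-\Ns}\|f_+\|_{L^1(Q_1)}+C\sup_{Q_{3/4}}\big(T_\kappa+\bI_\kappa h_+\big).
\end{equation}
If $|w|\ge1/(4k)$ and $|v|\le1$, then $\kappa+|w|\ge c|v+w|$. Hence $T_\kappa\le C\bP_\kappa[\tail(f_+;B_{1/2})]$, and \eqref{bdd} follows.

The kernel $G$ is homogeneous of degree $\alpha-\Nd$ under the dilations, and $\{G>1\}$ has finite measure by \eqref{Gbasic}. So $G\in L^{p_*',\infty}$. In the same way $H\in L^{q_*',\infty}$. H\"older's inequality in Lorentz spaces gives
\begin{equation}\label{holder}
\bP_\kappa g(z)\le C\|g\|_{L^{p_*,1}(U_\kappa(z))},\qquad\bI_\kappa h_+(z)\le C\|h_+\|_{L^{q_*,1}(Q_\kappa(z))},
\end{equation}
which proves \eqref{lor}.

For the converse, note that $\kappa+|w|\le C|v+w|$ when $|v+w|\ge1/2$ and $|v|\le1$. Thus $\bP_\kappa[\tail(f;B_{1/2})]\le C\bM_\kappa f$ in $Q_{3/4}$, and Theorem~\ref{thm:mean}(ii) applies. \qed

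\begin{rem}\label{rem:recover}
For $p>p_*$, \eqref{holder} gives $\bP_\kappa g\le C_p\kappa^{2s-\Nd/p}\|g\|_{L^p(U_1)}$ in $Q_{3/4}$. Choosing $\kappa$ accordingly we obtain, for every $\delta\in(0,1]$,
\[
\sup_{Q_{1/2}}f\le C_p\,\delta^{-\frac{\Ns}{2s-\Nd/p}}\|f_+\|_{L^1(Q_1)}+C\|h_+\|_{L^{q_*,1}(Q_1)}+\delta\|\tail(f_+;B_{1/2})\|_{L^p(U_1)} .
\]
This implies \cite[Theorem 1.1]{APP}. Moreover $\|G(\tau,\cdot)\|_{L^{b'}}=C_b\tau^{-(p_*-1)/b}$. So in \eqref{lor} the tail may also be measured in $L^{a,1}_tL^b_x$ whenever $1/a+(p_*-1)/b=1$ and $1\le a<\infty$. The case $L^1_tL^\infty_x$ is the kinetic counterpart of the time-integrated tail in \cite{KW1}.
\end{rem}

\section{Strong Harnack inequalities}\label{sec:harnack}

\subsection{Proof of Theorem~\ref{thm:harnack}(i)}
Let $\rho=\max\{16,6^{1/\alpha}\}$, and take $R$ so large that $R^\alpha>12$ and $Q_{R_*\rho}(z)\subset Q_R$ for all $z\in Q^+$. If $z\in Q^+$ and $(t',x')\in U_2(z^-)$, then $\tau=t-t'\in(1,6)$, and $y=x-\tau v-x'$ satisfies $|y|\le15$. So $(\tau,y)\in\mathcal C_\rho$ and $G(\tau,y)\ge c$. Theorem~\ref{thm:mean}(ii) gives
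\begin{equation}\label{L1}
\int_{U_2(z^-)}\int_{\R^n}J(v)f\dd v\dd x\dd t\le C\inf_{Q^+}f .
\end{equation}
Combine this with \eqref{bdd} and \eqref{holder}, rescaled to $Q_2(z^-)$. \qed

\subsection{Proof of Theorem~\ref{thm:harnack}(ii)}
After a dilation we may assume that $z,z'\in(-1/2,0]\times B_1\times B_1$ and $I\supset[-2,0]$. Let $F=\check f$, and let $(t_0,X_0)$ and $(t_1,X_1)$ be the reflections of $z$ and $z'$. Then $0\le t_0-t_1\le1/2$. Letting $L\to\infty$ in Proposition~\ref{prop:super}, translated to $z'$, we get
\begin{equation}\label{glob}
\int_0^1\!\!\int_{\R^{2n}}H(T,X-\theta_TX_1)\,(J*F)(t_1+T,X)\dd X\dd T\le Cf(z').
\end{equation}

Put $b=2\beta(1+1/\alpha)$, fix an integer $k\ge1+p_*+b$, and let $k\kappa^\alpha=1/2$. Theorem~\ref{thm:mean}(i), used $k$ times, gives $f(z)\le C\bM_\kappa^kf(z)$. In reflected variables, a step of duration $\tau$ transports the point freely, displaces $x$ with density at most $g_\tau(y)=G(\tau,y)\one_{\{|y|<\tau\}}$, and then changes the velocity with density at most $CJ$. Let $\tau$ now be the total duration of the $k$ steps, and $\sigma_i$ the time remaining after the $i$-th. Then
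\[
f(z)\le C\int_0^{1/2}\!\!\int_{\R^{2n}}A_\tau(X-\theta_\tau X_0)\,(J*F)(t_0+\tau,X)\dd X\dd\tau ,
\]
where
\begin{gather*}
A_\tau=\int_{\tau>\sigma_1>\dots>\sigma_{k-1}>0}\nu*\mu_{\sigma_1}*\dots*\mu_{\sigma_{k-1}}\dd\sigma_1\cdots\dd\sigma_{k-1},\\
\nu=\big(g_{\tau-\sigma_1}*g_{\sigma_1-\sigma_2}*\dots*g_{\sigma_{k-1}}\big)(x)\dd x\otimes\delta_{\{v=0\}} .
\end{gather*}
One of the $k$ durations is at least $\tau/k$. By \eqref{Gbasic}, the density of $\nu$ in $x$ is thus at most $C\tau^{1-p_*}\one_{B_1}$. It follows that
\[
\nu*\mu_{\sigma_1}\le C\tau^{1-p_*}J(v)\one_{\{|x-\sigma_1v|<1\}}\le C\tau^{1-p_*}\Phi_{\sigma_1}.
\]
By Lemma~\ref{lem:conv}(b), the integrand of $A_\tau$ is at most $C\tau^{1-p_*}\sum_i\Phi_{\sigma_i}$. Hence
\[
A_\tau\le C\tau^{k-1-p_*}\int_0^\tau\Phi_\sigma\dd\sigma\le C\tau^b\int_0^\tau\Phi_\sigma\dd\sigma .
\]
On the other hand, the definition of $H$ gives $H(T,\cdot)\ge T^b\int_0^T\Phi_\sigma\dd\sigma$ for $T\le1$. Take $T=\tau+t_0-t_1\in[\tau,1]$. A bounded shift of the argument changes $\Phi_\sigma$ by at most a constant factor, so
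\[
A_\tau(X-\theta_\tau X_0)\le CH(T,X-\theta_TX_1).
\]
Now \eqref{glob} yields $f(z)\le Cf(z')$. \qed

\subsection{Proof of Theorem~\ref{thm:harnack}(iii)}
Let $n=1$. By \eqref{L1} and rescaling, it suffices to prove
\begin{equation}\label{one}
\sup_{Q_{1/2}}f\le C\int_{U_1}\int_\R J(v)f\dd v\dd x\dd t
\end{equation}
for nonnegative solutions in a domain containing $U_1\times\R$. In view of \eqref{iter}, we only need to bound $T_\kappa(z)$ for $z\in Q_{3/4}$ and one small $\kappa$.

At the point $z\circ(-\tau,-y,w)$ occurring in $T_\kappa(z)$, apply Theorem~\ref{thm:mean}(i) with radius $\rho_w=\kappa\br w^{-1/\alpha}$. Since $\rho_w^\alpha|v+w|\le\kappa^\alpha$, the corresponding cylinder lies in $U_1\times\R$ if $\kappa$ is small. We have
\[
(-\tau,-y,w)\circ(-\sigma,-y',w'-w)=(-\tau-\sigma,\,-y-y'-\sigma w,\,w').
\]
So $T_\kappa(z)$ is bounded by the integral of $f(z\circ(-\tau',-x',w'))$, over points of $U_1\times\R$, against the kernel
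\[
C\int_{|w|\ge1/(4k)}\frac{J(w)}{(\rho_w+|w'-w|)^\beta}\int_0^{\tau'}\big(G(\tau'-\sigma,\cdot)*G(\sigma,\cdot)\big)(x'-\sigma w)\dd\sigma\dd w .
\]
By Lemma~\ref{lem:conv}(a), the inner integral is at most $C\int_\R G(\tau',x'-\sigma w)\dd\sigma=C/|w|$. This is the step that requires $n=1$. The kernel is therefore at most
\[
C\int_\R\br w^{-\beta-1}(\rho_w+|w'-w|)^{-\beta}\dd w .
\]
Where $|w-w'|\le\br{w'}/2$ we have $\br w\asymp\br{w'}$, and this region contributes at most $C\br{w'}^{-\beta-1}\rho_{w'}^{-\alpha}\le CJ(w')$. In the remaining region the second factor is at most $CJ(w')$ and the first is integrable. Since $J(w')\le CJ(v+w')$, this proves \eqref{one}. \qed

\section{On the sharpness of the results}\label{sec:sharp}

We first construct solutions from data placed at distant velocities, following the idea of \cite{KW2,APP}. Let $\ell\ge2$ and $B'=B_1((\ell+2)e_1)$, and put
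\[
b(z)=\one_{B_\ell}(v)\int_{B'}K(t,x,v,w)\dd w\asymp\one_{B_\ell}(v),
\]
with constants that now depend on $\ell$. For bounded $g=g(t,x)\ge0$ with compact support, set
\[
u_g=\int\Gamma(\cdot\,;z')\,(gb)(z')\dd z',\qquad f_g=u_g+g\one_{B'} .
\]
The function $u_g$ is a bounded continuous energy solution with source $gb$, and $\Lc(g\one_{B'})=gb$ for $|v|<\ell$. So $f_g$ is a bounded nonnegative solution of \eqref{eq} with $h=0$ in $\R^{1+n}\times B_\ell$, where it equals $u_g$. By \eqref{back} and Lemma~\ref{lem:conv}(c),(d),
\begin{equation}\label{ug}
u_g(z)\le C\,\bP_\infty g(z)\quad\text{for all }z,\qquad u_g(t,x,0)\ge c\,\bP_1g(t,x,0),
\end{equation}
where $\bP_\infty$ denotes integration over all $\tau>0$ and $y\in\R^n$.

\subsection{Proof of Theorem~\ref{thm:sharp}}
Take $\ell=2$ and $g$ supported in $\overline{U_1}$. The map $g\mapsto\tail(f_g;B_{1/2})|_{U_1}$ is the restriction to nonnegative $g$ of a linear operator. This operator is bounded on $L^1(U_1)$ and on $L^\infty(U_1)$, because the evolution is a contraction on $L^1$ and $L^\infty$. By Calder\'on's theorem \cite[Chapter 3, Theorem 2.2]{BS}, it is bounded on $\mathbb X$. Furthermore $\|u_g\|_{L^1(Q_1)}\le C\|g\|_{L^1}\le C\|g\|_{\mathbb X}$, and $\|u_g\|_\infty\le C\|g\|_{L^{p_*,1}}$ by \eqref{ug}. The assumed estimate thus gives
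\begin{equation}\label{test}
u_g(0)\le C\big(\|g\|_{L^{p_*,1}}^{1/2}\|g\|_{\mathbb X}^{1/2}+\|g\|_{\mathbb X}\big),
\end{equation}
where $C$ now depends also on $A$ and $\mathbb X$.

Let $g_0$ be bounded on $U_1$, with decreasing rearrangement $g_0^*$. The set $\{-\tau<t<0,\ |x|<|t|^{1+1/\alpha}\}$ has measure $m(\tau)=|B_1|\tau^{p_*}/p_*$. Define
\[
g(t,x)=g_0^*(m(|t|))\,\one_{\{-1<t<0,\ |x|<|t|^{1+1/\alpha}\}} .
\]
Then $g^*\le g_0^*$. By \eqref{ug}, \eqref{Gbasic} and the monotonicity of $g_0^*$,
\[
u_g(0)\ge c\int_0^1g_0^*(m(\tau))\dd\tau=c'\int_0^{m(1)}g_0^*(\lambda)\lambda^{1/p_*-1}\dd\lambda\ge c''\|g_0\|_{L^{p_*,1}} .
\]
With \eqref{test} this gives $\|g_0\|_{L^{p_*,1}}\le C\|g_0\|_{\mathbb X}$. Monotone convergence removes the boundedness assumption on $g_0$. \qed

\subsection{Proof of Theorem~\ref{thm:harnack}(iv)}
The solutions below are continuous in $\Omega$, so it suffices to make $f(z^-)/f(0)$ large.

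Suppose first that $O\subset B_\ell$. Let $g$ be a probability density concentrated close enough to $(-2-\tau,0)$, where $0<\tau<1$. By \eqref{ug}, $f_g(z^-)\ge c\tau^{1-p_*}$ and $f_g(0)\le C$. Now let $\tau\to0$.

Suppose next that $n\ge2$ and $\overline U\subset\R\times B_\ell$. For large $L$ put $\sigma=2\ell/L$ and
\[
z_L=(-2-\sigma,\,-\ell e_1,\,Le_1).
\]
Let $\psi$ be a bounded probability density supported close to $z_L$. Then $f=\int\Gamma(\cdot\,;z')\psi(z')\dd z'$ is a nonnegative solution with $h=0$ in $U\times\R^n$. As $\psi$ concentrates, $f(z^-)/f(0)$ tends to $\Gamma(z^-;z_L)/\Gamma(0;z_L)$. Since $\beta>1$, we have
\[
\Phi(x,v)\le C|v|^{-\beta-1},\qquad\Phi(v/2,v)\asymp|v|^{-\beta-1}\quad\text{for }|v|\ge1 .
\]
The first bound and Theorem~\ref{thm:kernel} give $\Gamma(0;z_L)\le CL^{-\beta-1}$. On the other hand, $z_L^{-1}\circ z^-=(\sigma,-\sigma Le_1/2,-Le_1)$, so
\[
\Gamma(z^-;z_L)\asymp\sigma^{-D/\alpha}\big(L\sigma^{-1/\alpha}\big)^{-\beta-1}\asymp L^{(n-1)(1+1/\alpha)}L^{-\beta-1},
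\]
with constants depending on $\ell$. The ratio is at least $cL^{(n-1)(1+1/\alpha)}$, which tends to infinity with $L$. \qed

\begin{rem}\label{rem:order}
The condition $t\le t'$ in Theorem~\ref{thm:harnack}(ii) cannot be dropped. Fix $T>R^\alpha$, and let $f=\Gamma(\cdot\,;z_L)$ with $z_L=(-T,-(T-1)Le_1,Le_1)$. This is a global solution for $t>-T$, and the free trajectory from its pole crosses $x=0$ at time $-1$. By Theorem~\ref{thm:kernel}, $f(0)\asymp L^{-\beta-1}$ while $f(-2,0,0)\asymp L^{-2\beta}$. The ratio $f(0)/f(-2,0,0)$ is therefore unbounded as $L\to\infty$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{APP} F. Anceschi, G. Palatucci, M. Piccinini: De Giorgi--Nash--Moser theory for kinetic equations with nonlocal diffusions. arXiv:2401.14182.

\bibitem{AIN1} P. Auscher, C. Imbert, L. Niebel: Weak solutions to Kolmogorov--Fokker--Planck equations: regularity, existence and uniqueness. arXiv:2403.17464.

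\bibitem{AIN2} P. Auscher, C. Imbert, L. Niebel: Fundamental solutions to Kolmogorov--Fokker--Planck equations with rough coefficients: existence, uniqueness, upper estimates. arXiv:2403.17468.

\bibitem{AN} P. Auscher, L. Niebel: Existence and upper bounds of fundamental solutions to kinetic equations with rough non-local diffusion. arXiv:2610.06214.

\bibitem{BS} C. Bennett, R. Sharpley: \emph{Interpolation of Operators}. Academic Press, Boston, 1988.

\bibitem{BH} I. Blank, Z. Hao: The mean value theorem and basic properties of the obstacle problem for divergence form elliptic operators. \emph{Comm. Anal. Geom.} \textbf{23} (2015), 129--158.

\bibitem{DKP} A. Di Castro, T. Kuusi, G. Palatucci: Nonlocal Harnack inequalities. \emph{J. Funct. Anal.} \textbf{267} (2014), 1807--1836.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, A. F. Vasseur: Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{19} (2019), 253--295.

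\bibitem{Gru} F. Grube: Pointwise estimates of the fundamental solution to the fractional Kolmogorov equation. arXiv:2411.00687.

\bibitem{HZ} H. Hou, X. Zhang: Heat kernel estimates for nonlocal kinetic operators. \emph{Probab. Theory Related Fields} (2026). arXiv:2410.18614.

\bibitem{IS} C. Imbert, L. Silvestre: The weak Harnack inequality for the Boltzmann equation without cut-off. \emph{J. Eur. Math. Soc.} \textbf{22} (2020), 507--592.

\bibitem{KW1} M. Ka\ss mann, M. Weidner: The parabolic Harnack inequality for nonlocal equations. \emph{Duke Math. J.} \textbf{173} (2024), 3413--3451.

\bibitem{KW2} M. Ka\ss mann, M. Weidner: The Harnack inequality fails for nonlocal kinetic equations. \emph{Adv. Math.} \textbf{459} (2024), Art.~110030.

\bibitem{KM} T. Kilpel\"ainen, J. Mal\'y: The Wiener test and potential estimates for quasilinear elliptic equations. \emph{Acta Math.} \textbf{172} (1994), 137--161.

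\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire: Nonlocal equations with measure data. \emph{Comm. Math. Phys.} \textbf{337} (2015), 1317--1368.

\bibitem{LW} N. Liao, M. Weidner: Time-insensitive nonlocal parabolic Harnack estimates. arXiv:2409.20097.

\bibitem{Loh} A. Loher: Semi-local behaviour of non-local hypoelliptic equations: divergence form. arXiv:2404.05612.

\bibitem{Sto} L. F. Stokols: H\"older continuity for a family of nonlocal hypoelliptic kinetic equations. \emph{SIAM J. Math. Anal.} \textbf{51} (2019), 4815--4847.

\end{thebibliography}

\end{document}
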